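\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ray}{\mathrm{Ra}}
\newcommand{\Nuss}{\mathrm{Nu}}
\newcommand{\ez}{\mathbf{e}_z}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\numberwithin{equation}{section}

\begin{document}

\title[The exponent $1/3$ in weakly forced convection]{The heat transport exponent of weakly forced Rayleigh--B\'enard convection at infinite Prandtl number is $1/3$}
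\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling exponent of the Nusselt number for Rayleigh--B\'enard convection at infinite Prandtl number between no-slip plates, in two and three dimensions, with a nondegenerate additive noise in the temperature equation. For every initial temperature,
\[
\Nuss=\Ray^{1/3+o(1)}\qquad\text{as }\Ray\to\infty,
\]
uniformly over noise amplitudes $\Ray^{-a}\leq\sigma\leq1$, where $a$ is arbitrary. The mean temperature drop takes place in boundary layers of thickness $\Ray^{-1/3+o(1)}$. Both exponents are those predicted by Malkus.

The new part is the lower bound. We show that an unstably stratified region cannot stay nearly at rest, whatever the surrounding fluid does. In Lagrangian coordinates, the nonlinear terms and the influence of the surroundings lie close to a linear space of polylogarithmic dimension. The region has many more unstable directions than that, and in one of them nothing cancels the noise.
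\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A fluid layer heated from below starts to move once the Rayleigh number $\Ray$ is large. The resulting heat flux, divided by the flux of pure conduction, is the Nusselt number $\Nuss$. The main quantitative problem of the subject is to find the exponent with which $\Nuss$ grows. Malkus \cite{Mal54}, and later Howard \cite{How66}, argued that a thermal boundary layer thicker than $\Ray^{-1/3}$ is unstable and therefore cannot persist. This leads to the classical law $\Nuss\sim\Ray^{1/3}$.

One half of this law is a theorem at infinite Prandtl number with no-slip plates. The estimate $\Nuss\leq C\Ray^{1/3}$ was proved with logarithmic corrections in \cite{CD99,DOR06,OS11}, and without them in \cite{CM25}. For free-slip plates, the best upper exponent is $2/5$ \cite{DJLW26}. Upper bounds in stochastic settings are given in \cite{FGRW16,FLN26}.

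The other half fails for the unforced equations, because pure conduction is a solution at every $\Ray$. F\"oldes and Park \cite{FP26} recently showed that noise removes this obstruction. In two dimensions, at infinite Prandtl number, with free-slip plates and a noise of amplitude $\sigma$, they proved $\Nuss-1\geq c(\sigma^3\Ray)^{7/192}$ for large $\Ray$. Their theorem raises the question of whether a weak noise forces the full classical law. We show that it does, up to a factor $\Ray^{o(1)}$.

\begin{theorem}[Main result (informal)]
Consider convection at infinite Prandtl number between no-slip plates, in two or three dimensions, with the noise \eqref{eq:noise}. If the amplitude $\sigma\leq1$ is at least some negative power of $\Ray$, then for every initial temperature
\[
\lim_{\Ray\to\infty}\frac{\log\Nuss}{\log\Ray}=\frac13 .
\]
\end{theorem}

To our knowledge, this is the first time that matching upper and lower exponents have been proved for this system. The exponent does not depend on the noise. The noise injects temperature variance at a rate $O(\sigma^2)$, which may be $\Ray^{-100}$, while the flow dissipates variance at a rate of order $\Nuss$.

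The proof follows the physical argument. A layer of thickness $H$ with a temperature drop of order one overturns at the rate $\Ray H$. A weighted estimate in the style of \cite{DOR06,OS11} shows that the typical shear in the layer is at most $\Ray^{2/3+o(1)}$. Hence, for $H\gg\Ray^{-1/3}$, most boxes of size $H$ are nearly at rest on the time scale of the instability. We must show that such a box is rarely unstable. From \cite{FP26} we take the idea of freezing the stratification on a short time interval, projecting on an unstable direction, and using the bounded density of a Gaussian variable.

In \cite{FP26}, the error terms of the projected equation are made smaller than the noise. That is impossible here. The errors exceed the noise by a large power of $\Ray$, and the fluid outside the box is turbulent. In principle, this fluid could act as a feedback control that holds the box on a stable manifold. We therefore estimate the \emph{dimension} of the errors. In Lagrangian coordinates the nonlinearity is polynomial, so it maps spaces of polylogarithmic dimension into spaces of polylogarithmic dimension. By a Liouville-type lemma, the outside reaches a much smaller box through only boundedly many profiles. Iterating, we confine all errors, up to a remainder smaller than the noise, to one deterministic space of dimension $(\log\Ray)^C$. The number of unstable directions is a power of $\Ray$, so one of them is orthogonal to this space.

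Several ingredients have relatives elsewhere. Reachable sets of control systems have been bounded through their entropy in \cite{Shi08} and through their Kolmogorov widths in \cite{ZFB24}. Caccioppoli inequalities are used for low-rank approximation in \cite{BH03}. Lagrangian coordinates are standard for the Rayleigh--Taylor problem (see, for example, \cite{JJZ18}). Our treatment of the unstable modes is a finite-time form of the Lyapunov--Perron method.

\subsection{The main result}

Let $d\in\{2,3\}$, $L>0$ and $D\coloneqq(\R/L\mathbb Z)^{d-1}\times(0,1)$. We write $x=(x',z)$ and $u=(u',u_z)$, and we use $\nabla'$ and $\Delta'$ for horizontal derivatives. The system is
\begin{equation}\label{eq:system}
\begin{aligned}
&{-}\Delta u+\nabla p=\Ray\,T\ez,\qquad\divg u=0,\\
&dT+u\cdot\nabla T\,dt=\Delta T\,dt+\sigma\,dW,\\
&u=0\text{ at }z=0,1,\qquad T=1\text{ at }z=0,\qquad T=0\text{ at }z=1.
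\end{aligned}
\end{equation}
Let $(e_n)$ be the real trigonometric orthonormal basis of $L^2(D)$ consisting of Dirichlet eigenfunctions, $-\Delta e_n=\lambda_ne_n$. Fix an integer $r\geq4$ and independent standard Brownian motions $W^n$, and set
\begin{equation}\label{eq:noise}
W(t)\coloneqq\sum_n\lambda_n^{-r/2}e_nW^n_t .
\end{equation}
The solutions form a Feller process on $L^2(D)$ (see Proposition~\ref{prop:moments}). For an invariant probability measure $\mu$, we define
\[
\mathcal N(T)\coloneqq\frac1{\abs D}\int_D(u_zT-\partial_zT)\,dx,\qquad\Nuss_\mu\coloneqq\int\mathcal N\,d\mu .
\]

\begin{theorem}\label{thm:main}
Let $a\geq0$ and $0<\eta<1/3$. There is $\Ray_0$, depending only on $d,L,r,a,\eta$, such that the following holds whenever $\Ray\geq\Ray_0$ and $\Ray^{-a}\leq\sigma\leq1$.
\begin{enumerate}[label=(\roman*)]
\item Every invariant probability measure $\mu$ satisfies $\Ray^{1/3-\eta}\leq\Nuss_\mu\leq\Ray^{1/3+\eta}$.
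\item For every deterministic $T(0)\in L^2(D)$,
\[
\Ray^{1/3-\eta}\leq\liminf_{t\to\infty}\frac1t\,\E\int_0^t\mathcal N(T(s))\,ds\leq\limsup_{t\to\infty}\frac1t\,\E\int_0^t\mathcal N(T(s))\,ds\leq\Ray^{1/3+\eta}.
\]
\end{enumerate}
\end{theorem}

Part (i) applies to each ergodic component of $\mu$. By Birkhoff's theorem, the time average of $\mathcal N$ along any stationary solution therefore converges almost surely to a number in the same interval.

The lower bound comes from a statement about the mean profile. Let $\overline T(z)$ be the $\mu$-expectation of the horizontal average of $T$. Fix $\varphi_0\in C_c^\infty(1,2)$ with $\varphi_0\geq0$ and $\int\varphi_0=1$. The mean temperatures at distance about $H$ from the two plates are
\[
M_0(H)\coloneqq\int\overline T(Hz)\varphi_0(z)\,dz,\qquad M_1(H)\coloneqq\int\overline T(1-Hz)\varphi_0(z)\,dz .
\]

\begin{theorem}\label{thm:layers}
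Let $a\geq0$ and $0<\eta<1/3$. There are $c>0$ and $\Ray_0$, depending only on $d,L,r,a,\eta,\varphi_0$, such that, for $\Ray\geq\Ray_0$, $\Ray^{-a}\leq\sigma\leq1$ and every invariant probability measure,
\begin{equation}\label{eq:layers}
M_0(H)-M_1(H)\leq\Ray^{-c}\qquad\text{whenever }\Ray^{-1/3+\eta}\leq H\leq1/4 .
\end{equation}
\end{theorem}

Thus, the two layers of thickness $2\Ray^{-1/3+\eta}$ carry at least $1-o(1)$ of the imposed temperature difference. Layers of thickness $\Ray^{-1/3-\eta}$ carry only $o(1)$ of it, by \eqref{eq:drop} below and the upper bound.

\begin{remark}
The setting differs from that of \cite{FP26}. We take no-slip plates, for which the upper exponent $1/3$ is available, and our noise acts on all Fourier modes. We do not remove the factor $\Ray^{o(1)}$, and we do not treat finite Prandtl numbers or the limit $\sigma\to0$ at fixed $\Ray$.
\end{remark}

Section~\ref{sec:width} introduces the notion of width that measures the dimension of the errors. Section~\ref{sec:system} contains the a priori estimates and the upper bound. In Section~\ref{sec:main}, we deduce both theorems from a local statement, Proposition~\ref{prop:local}. Sections~\ref{sec:lagrange} and~\ref{sec:iteration} prove this proposition. Technical proofs are collected in Section~\ref{sec:technical} and Appendix~\ref{sec:appendix}.

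\subsection{Conventions and notation}

The numbers $d,L,r,a,\eta$ and the bump functions are fixed, and constants $C,c>0$ may depend on them. Further dependence is shown by subscripts. We set
\[
\eps\coloneqq\Ray^{-\eta/100},\qquad k\coloneqq\lceil100(a+r)/\eta\rceil,\qquad\text{so that}\quad\eps^k\leq\Ray^{-a-r}.
\]
There is one more parameter $\nu>0$, which is chosen last and is very small. It defines
\[
N\coloneqq\Ray^\nu,\qquad\tau\coloneqq N^{12},\qquad\gamma\coloneqq\frac{(\log\Ray)^2}\tau,\qquad R\coloneqq(N\tau)^{100^{k+1}}.
\]
We write
\[
X\preceq Y\qquad\text{if}\qquad X\leq C_\nu N^CY,\quad\text{with an exponent $C$ independent of $\nu$.}
\]
For instance, $R\preceq1$, $\gamma^{-1}\preceq1$ and $\log\Ray\preceq1$. Statements involving these parameters are claimed for sufficiently small $\nu$, and then for $\Ray$ sufficiently large depending on $\nu$. In particular, $\gamma\leq1$, and $X\preceq\eps$ implies $X\leq\eps^{1/2}$.

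An error is \emph{negligible} if it can be made $O(\Ray^{-K})$ for any prescribed $K$, possibly by increasing an auxiliary parameter such as the degree of a Taylor polynomial. For example, $e^{-\gamma\tau}$ is negligible. We abbreviate $L^2(0,\tau;L^\infty(B))$ to $L^2L^\infty(B)$, and similarly for other mixed norms.

\section{Widths of random trajectories}\label{sec:width}

Fix an event $\Gamma$. Later, the initial temperature will be deterministic, so objects that depend on it count as deterministic.

\begin{definition}
A subspace $V$ of a Banach space $\mathsf X$ is \emph{admissible} if it is deterministic and $\dim V\leq C_\nu(\log\Ray)^{C_\nu}$. For a random function $v:[0,\tau]\to\mathsf X$, we write $w_{\mathsf X}(v)\preceq\delta$ if there is an admissible $V$ such that
\[
\Bigl(\int_0^\tau e^{-2\gamma t}\dist(v(t),V)^2\,dt\Bigr)^{1/2}\preceq\delta\qquad\text{on }\Gamma .
\]
We write $w^*_{\mathsf X}(v)\preceq\delta$ if the same holds for $\sup_te^{-\gamma t}\dist(v(t),V)$.
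\end{definition}

We call these quantities \emph{widths}, and we apply the definition to vectors componentwise. Only values $\delta\geq\eps^{k+1}$ occur, so negligible errors do not affect widths. Width bounds are preserved by finite sums and by deterministic linear operators of norm $\preceq1$. Multiplication by a random scalar function $c(t)$ multiplies the bound by any deterministic bound for $\sup\abs c$ on $\Gamma$. Since $\tau\preceq1$ and $\gamma>0$,
\begin{equation}\label{eq:integrate}
w^*_{\mathsf X}(v)\preceq\delta\ \Longrightarrow\ w_{\mathsf X}(v)\preceq\delta\ \Longrightarrow\ w^*_{\mathsf X}\Bigl(\int_0^tv\Bigr)\preceq\delta .
\end{equation}

\subsection{Products}

\begin{lemma}\label{lem:product}
Let $B$ be a domain with $\abs B\preceq1$, let $n\geq0$ be fixed, and let $n+1<q<\infty$. Suppose that, on $\Gamma$, $\norm{y_i}_{L^\infty L^\infty(B)}\preceq\eps$ for $1\leq i\leq n$ and $\norm\xi_{L^2L^\infty(B)}\preceq\eps$. If $w^*_{L^q(B)}(y_i)\preceq\delta$ and $w_{L^q(B)}(\xi)\preceq\delta$, then
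\[
w_{L^{q/(n+1)}(B)}(y_1\cdots y_n\xi)\preceq\eps^n\delta .
\]
\end{lemma}

\begin{proof}
At each time, replace every factor by its nearest point in the corresponding admissible space. The new factor has at most twice the $L^q$ norm of the old one, because the space contains $0$. The new product lies in the span of the products of basis vectors, which is admissible. Estimate the difference one factor at a time by H\"older's inequality. The weight $e^{-\gamma t}$ goes with the factor being replaced, and the other factors are bounded without a weight.
\end{proof}

\subsection{Holomorphic families}

\begin{lemma}\label{lem:holo}
Let $\cK(t)$, $t\in[t_0,t_0']$, be deterministic bounded operators between two Banach spaces. Suppose that $\cK$ extends holomorphically to each disk $\abs{s-t}<t/2$. Suppose also that $1/t_0$, $t_0'$ and the norm of the extension are bounded by a power of $\Ray$. Then, for each admissible $V$ and each $K$, there is an admissible $V'$ with
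\[
\dist(\cK(t)v,V')\leq\Ray^{-K}\norm v\qquad\text{for all }v\in V,\ t\in[t_0,t_0'] .
\]
\end{lemma}

\begin{proof}
Cover $[t_0,t_0']$ by $O(\log\Ray)$ intervals $[t_j,\frac54t_j]$. On each, the Taylor series at $t_j$ converges geometrically, so $O(\log\Ray)$ terms give the accuracy $\Ray^{-K}$. Let $V'$ be spanned by the images of $V$ under these $O(\log^2\Ray)$ Taylor coefficients.
\end{proof}

\section{Infinite Prandtl number convection}\label{sec:system}

\subsection{Solutions and invariant measures}

For a stationary solution, a bar denotes the expectation of the horizontal average, and $\langle\cdot\rangle$ denotes the expectation of the average over $D$. We write $\Nuss=\Nuss_\mu$. The following facts are proved in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:moments}
Let $0<\sigma\leq1$ and $\Ray\geq1$. The system \eqref{eq:system} defines a Feller process on $L^2(D)$. For deterministic $T(0)$, every limit point of $\frac1t\E\int_0^t\mathcal N(T(s))\,ds$ as $t\to\infty$ equals $\Nuss_\mu$ for some invariant probability measure $\mu$. For every stationary solution, $j\geq1$ and $\nu>0$,
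\begin{gather}
\langle\abs{\nabla u}^2\rangle=\Ray(\Nuss-1),\qquad\langle\abs{\nabla T}^2\rangle\leq C\Nuss,\qquad\overline{u_zT}-\partial_z\overline T=\Nuss,\label{eq:balances}\\
-C\leq\overline T(z)\leq1+Cz^{1/2},\label{eq:overshoot}\\
\E\sup_{t\leq1}\norm T_{L^\infty(D)}^j\leq C_{j,\nu}\Ray^\nu,\qquad\E\sup_{t\leq1}\norm T_{C^{3/2}(D)}^j\leq C_j\Ray^{2j}.\label{eq:sup}
\end{gather}
Moreover, for every $\varrho<r-d/2$ and $t_1>0$,
\begin{equation}\label{eq:Wmoment}
\E\sup_{t\leq t_1}\norm{W(t)}_{C^\varrho(D)}^j\leq C_{j,\varrho}\,t_1^{j/2}.
\end{equation}
\end{proposition}

By \eqref{eq:balances} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:drop}
\abs{1-M_0(H)}+\abs{M_1(H)}\leq C(H\Nuss)^{1/2}.
\end{equation}

\subsection{The weighted dissipation and the upper bound}

The next lemma is a subcritical version of the weighted inequalities of \cite{DOR06,OS11}. We prove it in Section~\ref{subsec:hardy}.

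\begin{lemma}\label{lem:hardy}
Let $0<\alpha<1$ and $T\in L^2(D)$, and let $u$ solve the Stokes problem in \eqref{eq:system}. Then
\[
\int_Dz^{-\alpha}\abs{\nabla u}^2\,dx\leq C_\alpha\Ray\int_Dz^{-\alpha}u_zT\,dx .
\]
\end{lemma}

\begin{proposition}\label{prop:upper}
For $0<\alpha<1$, every stationary solution satisfies
\[
\Nuss\leq C_\alpha\Ray^{1/(2+\alpha)},\qquad\langle z^{-\alpha}\abs{\nabla u}^2\rangle\leq C_\alpha\Ray^{1+1/(2+\alpha)}.
\]
\end{proposition}

\begin{proof}
Let $\beta\coloneqq\max(\Nuss,\Ray^{1/4})$. By \eqref{eq:balances},
\[
\mathcal F(h)\coloneqq\int_0^h\overline{u_zT}\,dz=h\Nuss+\overline T(h)-1 .
\]
For $h\geq\Ray^{-1/2}$, \eqref{eq:overshoot} gives $\mathcal F(h)\leq C\beta h$. Next, $u_z$ has zero horizontal mean, and both $u_z$ and $T-1$ vanish at $z=0$. Poincar\'e's inequality on $(0,h)$ therefore gives
\begin{equation}\label{eq:flux}
\abs{\mathcal F(h)}\leq Ch^2\Bigl(\int_0^h\overline{\abs{\nabla u}^2}\,dz\Bigr)^{1/2}\Nuss^{1/2}\leq Ch^2\Ray^{1/2}\Nuss .
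\end{equation}
Hence $\mathcal F(h)\leq C\beta h$ for all $h$. By Lemma~\ref{lem:hardy} and integration by parts,
\begin{equation}\label{eq:weighted}
\langle z^{-\alpha}\abs{\nabla u}^2\rangle\leq C_\alpha\Ray\Bigl(\mathcal F(1)+\alpha\int_0^1z^{-\alpha-1}\mathcal F(z)\,dz\Bigr)\leq C_\alpha\Ray\,\beta .
\end{equation}
We insert this in the first inequality of \eqref{eq:flux} and use $\overline T\geq-C$. The result is
\[
\Nuss\leq C/h+C_\alpha h^{1+\alpha/2}\Ray^{1/2}\beta .
\]
For $h=c_\alpha\Ray^{-1/(2+\alpha)}$, the last term is at most $\beta/2$. Thus $\beta\leq C_\alpha\Ray^{1/(2+\alpha)}$, and \eqref{eq:weighted} completes the proof.
\end{proof}

\subsection{Windows and the quiet event}\label{subsec:windows}

A \emph{window} consists of a horizontal position $x_0'$ and a scale $H$. We use two kinds.
\begin{itemize}
\item In a \emph{local window}, $\Ray^{-1/3+\eta}\leq H\leq H_*\coloneqq\min(1,L)/(20R)$. For $\rho\leq8R$ we set $B_\rho\coloneqq(-\rho,\rho)^{d-1}\times(0,\rho)$. The \emph{wall} is the face $z=0$.
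\item In a \emph{global window}, $H=1$, and $B_\rho\coloneqq D$ for every $\rho$. The wall consists of both plates, and all cutoff functions below equal $1$.
\end{itemize}
We put the origin at $(x_0',0)$ and measure length, time, velocity and pressure in the units $H$, $(\Ray H)^{-1}$, $\Ray H^2$ and $\Ray H$. The boxes $B_\rho$ refer to these variables, in which
\begin{equation}\label{eq:rescaled}
-\Delta u+\nabla p=T\ez,\qquad\divg u=0,\qquad dT+u\cdot\nabla T\,dt=\kappa\Delta T\,dt+dZ .
\end{equation}
Here $\kappa\coloneqq(\Ray H^3)^{-1}\leq\Ray^{-3\eta}$, and $Z$ is $\sigma W$ written in the new variables. We observe the solution for $0\leq t\leq\tau$, that is, up to the original time $t_1\coloneqq\tau/(\Ray H)\leq1$.

\begin{definition}
Let $\varrho\coloneqq r-d/2-\nu$. The \emph{quiet event} $\Gamma$ of the window is the event on which
\begin{equation}\label{eq:Q1}
\norm{\nabla u}_{L^2L^2(B_{8R})}\leq\eps^{44}
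\end{equation}
in the rescaled variables, and on which, in the original variables and for $0\leq t\leq t_1$,
\begin{equation}\label{eq:Q2}
\norm T_{L^\infty(D)}\leq N,\qquad\norm T_{C^{3/2}(D)}\leq\Ray^3,\qquad\norm W_{C^\varrho(D)}\leq Nt_1^{1/2}.
\end{equation}
\end{definition}

The size of the noise at the scale of the window is
\begin{equation}\label{eq:varsigma}
\varsigma\coloneqq\sigma(\Ray H)^{-1/2}H^{r-d/2},\qquad\eps^k\leq\varsigma\leq\Ray^{-1/3}.
\end{equation}
Write $Z=Z^\flat+Z^\sharp$. In a local window, $Z^\flat(t)$ is the Taylor polynomial of $Z(t)$ at the origin, of degree $\lfloor\varrho\rfloor=r-2$. In a global window, $Z^\flat=0$. By \eqref{eq:Q2} and $H^{-\nu}\leq N$, on $\Gamma$,
\begin{equation}\label{eq:Zsplit}
\text{the coefficients of }Z^\flat\text{ are }\preceq\Ray^{-1/3},\qquad\norm{Z^\sharp(t)}_{C^2(B_{8R})}\preceq\varsigma .
\end{equation}
In particular, $w_{L^\infty(B_{8R})}(Z)\preceq\varsigma$.

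Fix a smooth probability density $\chi_0$ supported in $\abs{x'}<\min(1,L)/2$. In the rescaled variables, the \emph{initial stratification} is
\[
f(z)\coloneqq\int T(0,x',z)\chi_0(x')\,dx' .
\]

\begin{definition}\label{def:unstable}
A \emph{test profile} is a smooth function $\psi(z)$ with $0\leq\psi\leq1$, $\int\abs{\psi'}\leq2$ and $\abs{\psi''}\leq N^2$. It must be supported in $[1,4]$ for a local window, and in $[1/N,1-1/N]$ for a global window. We call $T(0)$ \emph{unstable} in the window if $\int f\psi'\,dz\geq1/N$ for some test profile $\psi$.
\end{definition}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:layers}}\label{sec:main}

The main step is the following proposition, proved in Section~\ref{sec:iteration}.

\begin{proposition}\label{prop:local}
Let $\Ray^{-a}\leq\sigma\leq1$. If $T(0)$ is deterministic and unstable in a window, then the quiet event of that window satisfies $\PP(\Gamma)\preceq\eps$.
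\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Consider a stationary solution and a window of scale $H$. Let $x_0'$ be uniformly distributed and independent of the solution.

We first show that $\Gamma$ is likely. By \eqref{eq:sup} and \eqref{eq:Wmoment} with large $j$, the probability that \eqref{eq:Q2} fails is negligible. Proposition~\ref{prop:upper} with $\alpha=1-\nu$ gives, in the rescaled variables,
\[
\E\norm{\nabla u}^2_{L^2L^2(B_{8R})}\preceq H^{-d}(\Ray H)^{-2}H^{d-1}H^\alpha\Ray^{4/3}\preceq\Ray^{-2/3}H^{-2}\leq\Ray^{-2\eta}=\eps^{200}.
\]
Markov's inequality now yields $\PP(\Gamma^c)\preceq\eps$.

Fix a test profile $\psi$, and let $\mathcal D\coloneqq\int f\psi'\,dz$. We condition on $T(0)$ and $x_0'$ and apply Proposition~\ref{prop:local}. This gives $\PP(\Gamma\cap\{\mathcal D\geq1/N\})\preceq\eps$, and so $\PP(\mathcal D\geq1/N)\preceq\eps$. Since $\abs{\mathcal D}\leq2\norm{T(0)}_{L^\infty}$, it follows from \eqref{eq:sup} that
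\begin{equation}\label{eq:nodrop}
\int\overline T(Hz)\psi'(z)\,dz=\E\mathcal D\leq\frac1N+2\bigl(\E\norm{T(0)}_{L^\infty}^2\bigr)^{1/2}\,\PP(\mathcal D\geq1/N)^{1/2}\leq\frac2N .
\end{equation}
This holds for every $\nu$ below some $\nu_0>0$, once $\Ray$ is large. Fix $\nu$ so that $\nu'\coloneqq26\cdot100^{k+1}\nu<\nu_0$.

In a local window, take $\psi(z)=\int_{z/2}^z\varphi_0$. Then \eqref{eq:nodrop} becomes
\begin{equation}\label{eq:dyadic}
M_0(H)-M_0(2H)\leq2/N\qquad\text{for }\Ray^{-1/3+\eta}\leq H\leq H_* .
\end{equation}
The reflection $(z,T,u_z)\mapsto(1-z,1-T,-u_z)$ preserves the system and the law of the noise. Hence also $M_1(2H)-M_1(H)\leq2/N$ for these $H$.

For $H_*<h\leq1/4$, we use a global window with $\nu'$ in place of $\nu$, so that $N$ is replaced by $R^2$. The function $\psi$ with $\psi(0)=0$ and $h\psi'(z)=\varphi_0(z/h)-\varphi_0((1-z)/h)$ is then a test profile. Thus \eqref{eq:nodrop} gives
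\begin{equation}\label{eq:bulk}
M_0(h)-M_1(h)\leq2/R^2\qquad\text{for }H_*<h\leq1/4 .
\end{equation}
Given $H$ as in \eqref{eq:layers}, double it until it exceeds $H_*$. Adding \eqref{eq:dyadic}, its reflection and \eqref{eq:bulk}, we obtain $M_0(H)-M_1(H)\leq CN^{-1}\log\Ray\leq\Ray^{-\nu/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound in (i) is Proposition~\ref{prop:upper} with $\alpha$ close to $1$. For the lower bound, apply Theorem~\ref{thm:layers} with $\eta/2$ in place of $\eta$ and with $H=\Ray^{-1/3+\eta/2}$. By \eqref{eq:drop},
\[
\tfrac12\leq1-M_0(H)+M_1(H)\leq C(H\Nuss)^{1/2},
\]
so $\Nuss\geq c\Ray^{1/3-\eta/2}$. Part (ii) follows from (i) and Proposition~\ref{prop:moments}.
\end{proof}

\section{The Lagrangian system}\label{sec:lagrange}

From here to the end of Section~\ref{sec:technical}, except in Section~\ref{subsec:hardy}, we fix a window and a deterministic $T_0=T(0)$, and we use the rescaled variables. We may assume that $\Gamma$ is nonempty, so that $\abs{T_0},\abs f\leq N$. All pathwise estimates are made on $\Gamma$.

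\subsection{Linear estimates}

Consider the Stokes problem
\begin{equation}\label{eq:stokes}
-\Delta U+\nabla\varpi=\divg F+h,\qquad\divg U=G\quad\text{in }B_\rho,\qquad U=0\text{ on the wall},
\end{equation}
for $N\leq\rho\leq8R$. We use three consequences of the classical $L^q$ theory \cite[Chapter~IV]{Gal11}.
\begin{enumerate}[label=(S\arabic*)]
\item For $6\leq q<\infty$, there is a linear solution operator $\mathcal S:(F,h,G)\mapsto(U,\varpi)$ from $L^q\times L^6\times L^q$ to $W^{1,q}\times L^q$ on $B_\rho$, of norm $\preceq1$. In a global window, it solves \eqref{eq:stokes} with $G$ replaced by its mean-free part.
\item If $F=G=0$ and $q\in\{2,6\}$, every weak solution satisfies
\[
\norm{\nabla^2U}_{L^q(B_{\rho/2})}+\norm{\nabla\varpi}_{L^q(B_{\rho/2})}\preceq\norm h_{L^q(B_\rho)}+\norm{\nabla U}_{L^2(B_\rho)}.
\]
\item If $F=G=h=0$, then $(U,\varpi)$ is approximated in $W^{1,\infty}\times L^\infty$ on $B_{\rho/N}$ by polynomials of degree at most $C_\nu$. The error is a negligible multiple of $\norm{\nabla U}_{L^2(B_\rho)}$. In a global window, $U=0$ and $\varpi$ is constant.
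\end{enumerate}
For (S1), write $h$ as the divergence of the gradient of its potential, which is a bounded field because $6>d$. Then extend the data by zero, and use the estimate $\norm{\nabla U}_{L^q}+\norm\varpi_{L^q}\leq C\norm{(F,G)}_{L^q}$ in the half-space or in $D$. Statement (S2) is local regularity up to a flat boundary. For (S3), use Taylor's formula and the local bounds $\abs{\nabla^jU}+\abs{\nabla^{j-1}\varpi}\leq C_j\rho^{1-j}\norm{\nabla U}_{L^2(B_\rho)}$ on $B_{\rho/2}$, valid for $j\geq2$.

For the heat equation we need the following lemma, proved in Section~\ref{subsec:heat}.

\begin{lemma}\label{lem:heat}
Let $N\leq\rho\leq4R$, and let $\vartheta$ solve $\partial_t\vartheta-\kappa\Delta\vartheta=\divg F+h$ in $B_\rho$, with $\vartheta(0)=T_0$ and $\vartheta=1-Hz$ on the wall. Suppose that $\sup_t\norm\vartheta_{C^{3/2}(B_\rho)}\leq\Ray^C$ and $\norm{(F,h)}_{L^2L^\infty(B_\rho)}\preceq1$. Then:
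\begin{enumerate}[label=(\roman*)]
\item $\norm{\kappa\nabla\vartheta}_{L^2L^\infty(B_{\rho/2})}\preceq\kappa^{1/2}+\norm{(F,h)}_{L^2L^\infty(B_\rho)}$;
\item if $1<q<\infty$ and $w_{L^q(B_\rho)}(F,h)\preceq\delta$, then $w_{L^q(B_{\rho/2})}(\kappa\nabla\vartheta)\preceq\delta$.
\end{enumerate}
\end{lemma}

\subsection{The change of variables}

Let $X(t,x)=x+Y(t,x)$ be the flow of $u$, with $Y(0)=0$. Let $\Theta\coloneqq T-Z$ and $P(z)\coloneqq\int_0^zf$. Let $p_0(t)$ be the mean of $p-P$ over $B_{2R}$. We define
\[
U\coloneqq\partial_tY,\qquad\zeta\coloneqq Y_z,\qquad\varpi\coloneqq p\circ X-P(z)-p_0(t),\qquad J\coloneqq\kappa\nabla(\Theta\circ X),
\]
where $Y_z$ is the vertical component of $Y$. We collect the unknowns in $\Xi\coloneqq(U,\nabla U,\varpi,J)$. The next lemma, proved in Section~\ref{subsec:small}, says that all of them are small.

\begin{lemma}\label{lem:small}
On $\Gamma$, we have $X(t,B_R)\subset B_{2R}$ for $t\leq\tau$, and
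\[
\norm\Xi_{L^2L^\infty(B_R)}+\norm{(Y,\nabla Y)}_{L^\infty L^\infty(B_R)}\preceq\eps,\qquad\sup_t\norm{\Theta\circ X}_{C^{3/2}(B_R)}\leq\Ray^C .
\]
\end{lemma}

Write $(\nabla Y)_{ij}=\partial_jY_i$, and set
\[
A\coloneqq(I+\nabla Y)^{-1},\qquad E\coloneqq AA^{\mathsf T}-I,\qquad Q\coloneqq(\nabla Y)^2A .
\]
Since $\det\nabla X=1$, the matrix $A$ is a polynomial of degree $d-1$ in $\nabla Y$. Also $A=I-\nabla Y+Q$. Summing over repeated indices, we have the Piola identity $\partial_jA_{ji}=0$ and the rule $(\partial_iv)\circ X=\partial_j(A_{ji}\,v\circ X)$. The temperature equation therefore becomes
\begin{equation}\label{eq:lagheat}
\partial_t(\Theta\circ X)-\kappa\Delta(\Theta\circ X)=\divg(EJ)+b,\qquad b\coloneqq\kappa(\Delta Z)\circ X-U\cdot(\nabla Z)\circ X .
\end{equation}
Integrating in time, we obtain
\[
T\circ X=T_0+\divg\int_0^t(J+EJ)+\int_0^tb+Z\circ X .
\]
The pressure gradient transforms into
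\[
(\partial_ip)\circ X=\partial_j(A_{ji}\varpi)+fA_{di}=\partial_j(A_{ji}\varpi)+f\delta_{id}-f\partial_i\zeta+fQ_{di}.
\]
Hence the Stokes equations in $B_R$ take the form
\begin{equation}\label{eq:lagstokes}
-\Delta U+\nabla\varpi=f\nabla\zeta+Z\ez+\divg F+h,\qquad\divg U=G,\qquad U=0\text{ on the wall},
\end{equation}
where $(\divg F)_i=\partial_jF_{ij}$ and
\begin{equation}\label{eq:errors}
\begin{aligned}
F_{ij}&\coloneqq E_{jl}\partial_lU_i-(A-I)_{ji}\varpi+\delta_{id}\int_0^t(J+EJ)_j,\\
h_i&\coloneqq\delta_{id}\Bigl(T_0-f+\int_0^tb+Z\circ X-Z\Bigr)-fQ_{di},\\
G&\coloneqq-(A-I)_{ji}\partial_jU_i .
\end{aligned}
\end{equation}
By Lemma~\ref{lem:small} and \eqref{eq:Zsplit}, $\norm{(F,h,G)}_{L^2L^\infty(B_R)}\preceq1$. The term $f\nabla\zeta$ in \eqref{eq:lagstokes} produces the instability, and $F$, $h$, $G$ are the errors.

\section{Proof of Proposition~\ref{prop:local}}\label{sec:iteration}

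We alternate two estimates. The first says that the errors have smaller width than the solution.

\begin{proposition}\label{prop:nonlinear}
Let $N\leq\rho\leq R$ and $6(r+1)\leq q<\infty$. If $w_{L^q(B_\rho)}(\Xi)\preceq\delta$, then
\[
w_{L^{q/(r+1)}(B_{\rho/2})}(J,F,h,G)\preceq\eps(\delta+\varsigma).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:integrate}, $w^*_{L^q(B_\rho)}(Y,\nabla Y)\preceq\delta$. The quantities $EJ$, $E\nabla U$, $(A-I)\varpi$, $G$ and $Q$ are sums of monomials of degree between $2$ and $5$. In each monomial, all factors except at most one are entries of $\nabla Y$. By Lemmas~\ref{lem:product} and~\ref{lem:small}, these quantities have width $\preceq\eps\delta$ in $L^{q/(r+1)}(B_\rho)$.

In $b$ and $Z\circ X-Z$, we split $Z$ as in \eqref{eq:Zsplit}. The terms containing $Z^\sharp$ are pointwise $\preceq(\kappa+\abs U+\abs Y)\varsigma$, so they have width $\preceq\eps\varsigma$. The terms containing $Z^\flat$ are sums of monomials of degree at most $r$ in $(x,Y,U)$. These are at most linear in $U$, and their coefficients are scalar functions of time of size $\preceq\eps$. A monomial in $x$ alone stays in a fixed one-dimensional space. The others have width $\preceq\eps\delta$, by Lemma~\ref{lem:product}.

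Lemma~\ref{lem:heat}(ii), applied to \eqref{eq:lagheat}, now gives the bound for $J$. The bounds for $F$ and $h$ follow from \eqref{eq:errors} and \eqref{eq:integrate}, since $f$ and $T_0-f$ are deterministic.
\end{proof}

The second estimate goes from the errors back to the solution, on a smaller box. It uses no information on the flow outside $B_\rho$. We prove it in Section~\ref{subsec:linear}.

\begin{proposition}\label{prop:linear}
Let $\rho=\rho_*^{100}\leq R$ with $\rho_*\geq N\tau$, and let $6\leq q<\infty$. Suppose that $w_{L^q(B_{\rho/2})}(F,h,G)\preceq\delta$. Then:
\begin{enumerate}[label=(\roman*)]
\item $w_{L^q(B_{\rho_*})}(U,\nabla U,\varpi)\preceq\delta+\varsigma$;
\item if $T_0$ is unstable in the window, then $\PP(\Gamma)\preceq\delta/\varsigma$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $R_j\coloneqq R^{100^{-j}}$ and $q_j\coloneqq6(r+1)^{k+1-j}$. We claim that
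\[
w_{L^{q_j}(B_{R_j})}(\Xi)\preceq\eps^j+\varsigma\qquad\text{for }0\leq j\leq k .
\]
For $j=0$, this follows from Lemma~\ref{lem:small} with $V=\{0\}$. Propositions~\ref{prop:nonlinear} and~\ref{prop:linear}(i) give the step from $j$ to $j+1$. The number $k$ of steps does not depend on $\nu$ or $\Ray$. Hence the spaces remain admissible, and the exponents hidden in $\preceq$ remain independent of $\nu$.

By \eqref{eq:varsigma}, the width at $j=k$ is $\preceq\varsigma$. One more use of Proposition~\ref{prop:nonlinear} gives
\[
w_{L^6(B_{R_k/2})}(F,h,G)\preceq\eps\varsigma .
\]
Since $R_k=(N\tau)^{100}$, Proposition~\ref{prop:linear}(ii) applies and yields $\PP(\Gamma)\preceq\eps$.
\end{proof}

\section{Proofs of the technical results}\label{sec:technical}

\subsection{Proof of Lemma~\ref{lem:hardy}}\label{subsec:hardy}

We expand in horizontal Fourier modes. The velocity has no zero mode. At a wave vector $\xi\neq0$, the coefficient $v\coloneqq\hat u_z$ belongs to $H^4\cap H_0^2(0,1)$ and satisfies
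\[
(\abs\xi^2-\partial_z^2)^2v=\Ray\abs\xi^2\hat T,\qquad\abs\xi^2\abs{\widehat{\nabla u}}^2=\abs{v''}^2+2\abs\xi^2\abs{v'}^2+\abs\xi^4\abs v^2 .
\]
It suffices to bound each of the three terms of $\operatorname{Re}\int z^{-\alpha}\bar v\,(v''''-2\abs\xi^2v''+\abs\xi^4v)$ below by $c_\alpha$ times the weighted integral of the matching term on the right. This is trivial for the last term. For the middle term, Hardy's inequality $\int z^{-\alpha}\abs{v'}^2\geq\frac{(1+\alpha)^2}4\int z^{-\alpha-2}\abs v^2$ gives
\[
-\operatorname{Re}\int z^{-\alpha}\bar vv''=\int z^{-\alpha}\abs{v'}^2-\frac{\alpha(1+\alpha)}2\int z^{-\alpha-2}\abs v^2\geq\frac{1-\alpha}{1+\alpha}\int z^{-\alpha}\abs{v'}^2 .
\]
For the first term, let $\phi=z^{-\alpha}$. Since $v=O(z^2)$, integration by parts gives
\[
\operatorname{Re}\int\phi\,\bar vv''''=\int\Bigl(\phi\abs{v''}^2-2\phi''\abs{v'}^2+\tfrac12\phi''''\abs v^2\Bigr).
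\]
Extend $v$ by zero to $z>1$, write $v=z^{(3+\alpha)/2}g(\log z)$, and apply Plancherel's theorem to $g$, with frequency $y$. The right side has the symbol
\[
y^4+\frac{5-3\alpha^2}2\,y^2+\frac{(9-\alpha^2)(1-\alpha^2)}{16}\geq c_\alpha(1+y^4).
\]
The symbol of $\int\phi\abs{v''}^2$ is at most $C(1+y^4)$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:heat}}\label{subsec:heat}

Subtracting $1-Hz$, we may assume that $\vartheta$ vanishes on the wall. Let $S(t)=e^{t\kappa\Delta}$ be the Dirichlet heat semigroup of the half-space, or of $D$ in a global window. By the method of images, it is holomorphic for $\abs{\arg t}\leq\pi/4$, and on every $L^q$, $1\leq q\leq\infty$,
\begin{equation}\label{eq:heatbounds}
\norm{\kappa\nabla S(t)}\leq C(\kappa/\abs t)^{1/2},\qquad\norm{\kappa\nabla S(t)\divg}\leq C/\abs t .
\end{equation}
Let $\chi$ be a smooth cutoff that equals $1$ on $B_{3\rho/4}$ and vanishes near the faces of $B_\rho$ other than the wall. Let $t_0$ be a large negative power of $\Ray$. The $C^{3/2}$ bound shows that $\nabla(S(t_0)-I)(\chi\vartheta)$ is negligible in $L^\infty$. Apply Duhamel's formula to $\chi\vartheta$. The commutator terms are supported outside $B_{3\rho/4}$. Their contribution on $B_{\rho/2}$ is at most $e^{-c/(\kappa\tau)}$ times a power of $\Ray$, which is negligible. Thus, on $B_{\rho/2}$ and up to a negligible error,
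\[
\kappa\nabla\vartheta(t)=\kappa\nabla S(t+t_0)(\chi\vartheta(0))+\int_0^t\kappa\nabla S(t-s+t_0)\bigl(\divg(\chi F)+\chi h\bigr)(s)\,ds .
\]
Since $\int_0^\tau(t+t_0)^{-1}dt\preceq1$, part (i) follows from \eqref{eq:heatbounds} and Young's inequality in time.

For (ii), split $(F,h)(s)$ into its nearest point in the admissible space and a remainder. The remainder contributes $\preceq\delta$, by Young's inequality for the kernel multiplied by $e^{-\gamma(t-s)}\leq1$. By Lemma~\ref{lem:holo}, the nearest point and the deterministic vector $\chi\vartheta(0)$ contribute an element of an admissible space, up to a negligible error.\qed

\subsection{Proof of Lemma~\ref{lem:small}}\label{subsec:small}

Let $\mathcal E(t)\coloneqq\norm{\nabla u(t)}_{L^2(B_{8R})}$, so that $\norm{\mathcal E}_{L^2(0,\tau)}\leq\eps^{44}$.

\textbf{The velocity.} By (S2), \eqref{eq:Q2} and Morrey's inequality,
\begin{equation}\label{eq:holder}
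\norm{\nabla u}_{C^{1/2}(B_{4R})}+[p-P]_{C^{1/2}(B_{4R})}\preceq1+\mathcal E .
\end{equation}
Interpolation between $L^2$ and $C^{1/2}$ in dimension $d\leq3$ gives $\norm{\nabla u}_{L^\infty(B_{4R})}\preceq\mathcal E^{1/4}+\mathcal E$. Since $u$ vanishes on the wall,
\begin{equation}\label{eq:usmall}
\norm{(u,\nabla u)}_{L^2L^\infty(B_{4R})}\preceq\eps^{11}.
\end{equation}
The claims about $X$, $Y$ and $U$ follow by Gr\"onwall's inequality. Using also \eqref{eq:holder}, we get $\norm{\nabla X}_{C^{1/2}(B_R)}\preceq1$. With \eqref{eq:Q2}, this gives the bound on $\Theta\circ X$.

\textbf{The diffusive flux.} We have $\partial_t\Theta-\kappa\Delta\Theta=-\divg(u\Theta)+\kappa\Delta Z-u\cdot\nabla Z$. Lemma~\ref{lem:heat}(i) and \eqref{eq:usmall} give $\norm{\kappa\nabla\Theta}_{L^2L^\infty(B_{2R})}\preceq\eps^{11}$. The chain rule then bounds $J$.

\textbf{The pressure.} Let $\phi\in C_c^\infty(B_{3R})$ and $\phi_1(z)\coloneqq\int\phi\,dx'$. The function $\phi-\chi_0\phi_1$ has zero horizontal integral. Hence it equals $\nabla'\cdot\Phi$ for some $\Phi\in C_c^\infty(B_{3R})$ with $\norm\Phi_{C^2}\preceq\norm\phi_{C^2}$. By the definition of $f$,
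\[
\int(T(t)-f)\phi=\int T(t)\,\nabla'\cdot\Phi+\int(T(t)-T_0)\chi_0\phi_1 .
\]
The Stokes equations imply $\nabla'T=\Delta(\partial_zu'-\nabla'u_z)$, so the first term is $\preceq\mathcal E(t)\norm\phi_{C^2}$. The second is $\preceq\eps^{11}\norm\phi_{C^2}$, by the equation for $T$, \eqref{eq:Zsplit} and \eqref{eq:usmall}. Since $\nabla(p-P)=\Delta u+(T-f)\ez$, we conclude that
\[
\Bigl|\int\phi\,\nabla(p-P)\Bigr|\preceq(\mathcal E+\eps^{11})\norm\phi_{C^2}.
\]
Now mollify $p-P$ at the scale $\eps^2$, at points of $B_{2R}$ whose distance from the wall exceeds $\eps^2$. The mollifier has $C^2$ norm at most $C\eps^{-10}$. Therefore the mollified function has oscillation $\preceq\eps^{-10}\mathcal E+\eps$. By \eqref{eq:holder}, every value of $p-P$ on $B_{2R}$ differs from a value of the mollified function by $\preceq\eps(1+\mathcal E)$. Thus $\norm{p-P-p_0}_{L^2L^\infty(B_{2R})}\preceq\eps$. Finally, $\abs{P(z+\zeta)-P(z)}\leq N\abs\zeta$, and the bound on $\varpi$ follows.\qed

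\subsection{A Liouville-type lemma}

The linearized problem involves the operator $f'\Delta'$. As $f$ is only bounded, we define it by
\[
\cM v\coloneqq\partial_z\nabla'\cdot(f\nabla'v)-\Delta'(f\partial_zv).
\]
On each $B_\rho$, it maps $H^1$ to $H^{-2}$ with norm $\preceq1$. For $v\in H^2$ and $\phi\in H_0^2$, horizontal integration by parts gives the symmetric expression
\begin{equation}\label{eq:Mform}
\langle\cM v,\phi\rangle=\int f\,\partial_z(\nabla'v\cdot\nabla'\phi)\,dx .
\end{equation}

\begin{lemma}\label{lem:liouville}
Consider a local window. Let $\rho_1\geq1$, $(N\tau\rho_1)^{30}\leq\rho\leq R$ and $m\geq3$. There is a real space $V\subset H^2(B_{\rho_1})$ of dimension at most $C_m$, depending only on $f$, $\rho_1$ and $m$, with the following property. Let $s=\gamma+i\omega$ with $\abs\omega\geq\pi/\tau$. If $v\in H^2(B_\rho;\mathbb C)$ satisfies
\[
s\Delta^2v=\cM v\text{ in }B_\rho,\qquad v=\partial_zv=0\text{ on the wall},
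\]
then $\dist_{H^2(B_{\rho_1})}(v,V+iV)\leq C_mN^{2-2m}\norm v_{H^1(B_\rho)}$.
\end{lemma}

\begin{proof}
Normalize $\norm v_{H^1(B_\rho)}=1$, and let $\Lambda\coloneqq N\tau\rho_1$.

\textbf{Horizontal derivatives are small.} Let $\chi$ be a real cutoff that vanishes near the faces of $B_\rho$ other than the wall, with $\abs{\nabla^j\chi}\leq C_m\rho^{-j}$ for $j\leq3$. Put $\vartheta\coloneqq\chi v\in H_0^2(B_\rho)$, and test the equation with $\chi^2\bar v$. One integration by parts in the last term of
\[
\int\Delta v\,\Delta(\chi^2\bar v)=\norm{\Delta\vartheta}_{L^2}^2-\int([\Delta,\chi]v)\Delta\bar\vartheta+\int\Delta v\,[\Delta,\chi]\bar\vartheta
\]
shows that the two commutator terms are at most $C_m\rho^{-1}(\norm{\Delta\vartheta}_{L^2}+1)$. By \eqref{eq:Mform},
\[
\operatorname{Im}\langle\cM v,\chi^2\bar v\rangle=2\operatorname{Im}\int f\,\partial_z(\bar\vartheta\,\nabla'\chi\cdot\nabla'v).
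\]
In the term containing $\nabla'\partial_zv$, we move $\nabla'$ to the other factors, which is possible because $f$ depends only on $z$. The whole expression is then at most $C_mN/\rho$. Taking imaginary parts in the tested equation, and using $(\abs s+N)/\abs\omega\leq CN\tau$, we find
\[
\norm{\Delta\vartheta}_{L^2}^2\leq C_m\frac{N\tau}\rho\bigl(\norm{\Delta\vartheta}_{L^2}+1\bigr).
\]
Hence $\norm{\nabla^2\vartheta}_{L^2}=\norm{\Delta\vartheta}_{L^2}\leq C_m(N\tau/\rho)^{1/2}$. Since $\norm{\nabla\vartheta}_{L^2}^2\leq\norm\vartheta_{L^2}\norm{\Delta\vartheta}_{L^2}$, it follows that
\[
\norm{\nabla v}_{H^1(\{\chi=1\})}\leq C_m(N\tau/\rho)^{1/4}\leq C_m\Lambda^{-7}.
\]
Horizontal difference quotients of $v$ solve the same problem. We may therefore iterate this estimate on nested boxes between $B_\rho$ and $B_{\rho/2}$. With Sobolev's embedding in $x'$, we obtain for horizontal multi-indices $\alpha$
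\begin{equation}\label{eq:horizontal}
\sup_{x'\in[-\rho_1,\rho_1]^{d-1}}\norm{\partial^\alpha v(x',\cdot)}_{H^2(0,\rho_1)}\leq C_m\Lambda^{-7\abs\alpha},\qquad\abs\alpha\leq m+3 .
\end{equation}

\textbf{The vertical profiles.} Let $v_\alpha(z)\coloneqq\partial^\alpha v(0,z)$. By \eqref{eq:horizontal} and Taylor's formula,
\begin{equation}\label{eq:taylor}
\Bigl\|v-\sum_{\abs\alpha<m}\frac{(x')^\alpha}{\alpha!}v_\alpha\Bigr\|_{H^2(B_{\rho_1})}\leq C_m\Lambda^{2-6m}.
\end{equation}
Let $1_i$ denote the $i$th unit multi-index. Differentiating the equation horizontally at $x'=0$ gives
\[
v_\alpha''''=\sum_i\bigl(s^{-1}f'v_{\alpha+2\cdot1_i}-2v''_{\alpha+2\cdot1_i}\bigr)-\sum_{i,j}v_{\alpha+2\cdot1_i+2\cdot1_j}.
\]
Let $\mathcal I$ be integration in $z$ from $0$, and consider the three operators
\[
g\mapsto\mathcal I^2g,\qquad g\mapsto\mathcal I^4g,\qquad g\mapsto\mathcal I^3(fg)-\mathcal I^4(fg').
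\]
They do not depend on $s$, and their norms on $H^2(0,\rho_1)$ are at most $CN\rho_1^4$. Integrating four times, we write $v_\alpha$ as a cubic polynomial plus a combination of these operators applied to profiles $v_{\alpha'}$ with $\abs{\alpha'}\in\{\abs\alpha+2,\abs\alpha+4\}$. The coefficients are at most $C\tau$. Repeat this substitution until every remaining profile has $\abs{\alpha'}\geq m$.

Let $V_1$ be the span of all products of at most $m$ of the three operators, applied to cubic polynomials. By \eqref{eq:horizontal}, each $v_\alpha$ with $\abs\alpha<m$ lies within $C_m\Lambda^{4m-7m}$ of $V_1+iV_1$. Let $V$ be spanned by the functions $(x')^\alpha g(z)$ with $\abs\alpha<m$ and $g\in V_1$. Then \eqref{eq:taylor} gives $\dist(v,V+iV)\leq C_m\Lambda^{2-2m}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:linear}}\label{subsec:linear}

Let $B\coloneqq B_{\rho/4}$ and $\rho_1\coloneqq N\rho_*$. Then $(N\tau\rho_1)^{30}\leq\rho_*^{90}\leq\rho/4$.

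\textbf{Step 1: a scalar equation.} Let $(U^0,\varpi^0)\coloneqq\mathcal S(F,h,G)$ on $B_{\rho/2}$. In a global window, $G=\divg U$ has mean zero, so $\mathcal S$ solves \eqref{eq:stokes} exactly. Put
\[
\zeta^0\coloneqq\int_0^tU^0_z,\qquad\zeta^1\coloneqq\zeta-\zeta^0 .
\]
By (S1) and \eqref{eq:integrate}, $w^*_{W^{1,q}(B)}(\zeta^0)\preceq\delta$. The field $U-U^0$ is divergence-free, vanishes on the wall, and solves the Stokes equations with the force $f\nabla\zeta+Z\ez$. Hence $\zeta^1=\partial_z\zeta^1=0$ on the wall, and (S2) gives $\norm{\partial_t\zeta^1}_{L^2H^2(B)}\preceq1$.

If $-\Delta v+\nabla p=g$ and $\divg v=0$, then $\Delta^2v_z=\partial_z\nabla'\cdot g'-\Delta'g_z$, where $g'$ is the horizontal part of $g$. Therefore
\begin{equation}\label{eq:scalar}
\Delta^2\partial_t\zeta^1=\cM\zeta^1+\cM\zeta^0-\Delta'Z\quad\text{in }B,\qquad\zeta^1(0)=0 .
\end{equation}

\textbf{Step 2: a boundary value problem in time.} Let $\cH\coloneqq H_0^2(B)$, with the inner product $(v,\phi)_\cH\coloneqq\int\Delta v\,\Delta\phi$. Let $\Delta^{-2}:H^{-2}(B)\to\cH$ be the inverse bilaplacian. By \eqref{eq:Mform},
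\[
\cA\coloneqq\Delta^{-2}\cM-\gamma
\]
is a deterministic self-adjoint operator on $\cH$, with $\norm\cA\preceq1$. We cannot solve \eqref{eq:scalar} forward in time, because of the unstable modes. Instead, for $g\in L^2(0,\tau;\cH)$, let $v=\cR g$ be the solution of
\begin{equation}\label{eq:twisted}
\partial_tv=\Delta^{-2}\cM v+g,\qquad v(0)=-e^{-\gamma\tau}v(\tau).
\end{equation}
This solution is unique, since $1+e^{\tau\cA}$ is invertible. With $\cK(t)\coloneqq e^{t\cA}(1+e^{\tau\cA})^{-1}$, it is given by
\begin{equation}\label{eq:R}
e^{-\gamma t}\cR g(t)=\int_0^t\cK(t-s)e^{-\gamma s}g(s)\,ds-\int_t^\tau\cK(\tau+t-s)e^{-\gamma s}g(s)\,ds .
\end{equation}
By the spectral theorem, $\norm{\cK(t)}\leq1$ in the strip $0\leq\operatorname{Re}t\leq\tau$. Also, $\cK$ is holomorphic, and $\norm{\cK'(t)}\leq\norm\cA$ in this strip.

Apply Lemma~\ref{lem:holo} to $\cK(t)$ and to $\cK(\tau-t)$ on $[t_0,\tau/2]$, where $t_0$ is a large negative power of $\Ray$. The Lipschitz bound takes care of $[0,t_0]$. So the conclusion of that lemma holds for $\cK$ on all of $[0,\tau]$. Splitting $g(s)$ in \eqref{eq:R} into its orthogonal projection on an admissible space and a remainder, we see that, if $\norm g_{L^2\cH}\preceq1$,
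\begin{equation}\label{eq:Rwidth}
w_\cH(g)\preceq\delta'\quad\Longrightarrow\quad w^*_\cH(\cR g)\preceq\delta' .
\end{equation}

\textbf{Step 3: the influence of the outside.} Let $\zeta^e\coloneqq(1+e^{\gamma\tau})^{-1}\zeta^1(\tau)$. This function is independent of time and negligible in $H^2(B)$. The difference $\zeta^1-\zeta^e$ satisfies the boundary condition in \eqref{eq:twisted}. Set
\[
g_0\coloneqq\Delta^{-2}\cM(\zeta^0+\zeta^e),\qquad g_1\coloneqq\Delta^{-2}\Delta'Z .
\]
Then $w_\cH(g_0)\preceq\delta$ and $w_\cH(g_1)\preceq\varsigma$. Define $\zeta^2$ by
\begin{equation}\label{eq:decomposition}
\zeta^1=\zeta^e+\cR g_0-\cR g_1+\zeta^2 .
\end{equation}
By \eqref{eq:scalar}, $\Delta^2\partial_t\zeta^2=\cM\zeta^2$ in $B$. Moreover, $\zeta^2=\partial_z\zeta^2=0$ on the wall, and $\zeta^2(0)=-e^{-\gamma\tau}\zeta^2(\tau)$. In a global window, $\zeta^2$ takes values in $\cH$, and so it vanishes by uniqueness.

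In a local window, $e^{-\gamma t}\zeta^2$ is antiperiodic on $[0,\tau]$. Its norm in $H^1(0,\tau;H^2(B))$ is $\preceq1$, by Step~1, \eqref{eq:twisted} and \eqref{eq:R}. We expand it as
\[
e^{-\gamma t}\zeta^2(t)=\sum_{n\in\mathbb Z}v_ne^{i\omega_nt},\qquad\omega_n\coloneqq\frac{(2n+1)\pi}\tau .
\]
Then $(\gamma+i\omega_n)\Delta^2v_n=\cM v_n$ and $\abs{\omega_n}\geq\pi/\tau$. Parseval's identity and the Cauchy--Schwarz inequality give $\sum_n\norm{v_n}_{H^2(B)}\preceq1$. Lemma~\ref{lem:liouville} applies to all the $v_n$ with the same space $V$. Choosing $m$ large, we conclude that
\begin{equation}\label{eq:outside}
w^*_{H^2(B_{\rho_1})}(\zeta^2)\text{ is negligible.}
\end{equation}

\textbf{Step 4: proof of (i).} By \eqref{eq:Rwidth}, \eqref{eq:decomposition} and \eqref{eq:outside}, $w^*_{H^2(B_{\rho_1})}(\zeta^1)\preceq\delta+\varsigma$. Since $H^2\subset W^{1,6}$ and $q\geq6$,
\[
w_{L^6(B_{\rho_1})}(h+f\nabla\zeta+Z\ez)\preceq\delta+\varsigma .
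\]
On $B_{\rho_1}$, \eqref{eq:lagstokes} shows that $(U,\varpi)$ is the sum of $\mathcal S(F,h+f\nabla\zeta+Z\ez,G)$ and a solution of the homogeneous Stokes problem. The first summand has width $\preceq\delta+\varsigma$ in $W^{1,q}\times L^q$, by (S1). The velocity gradient of the second is $\preceq1$ in $L^2L^2$. By (S3), the second summand therefore has negligible width on $B_{\rho_1/N}=B_{\rho_*}$. This proves (i).

\textbf{Step 5: many unstable directions.} Suppose that $T_0$ is unstable, with test profile $\psi$. Let $\ell\coloneqq N^{-5}$. Fix a real $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi^2=1$, and put $\varphi_\ell(z)\coloneqq\ell^{-1}\varphi(z/\ell)^2$. Since $\abs f\leq N$ and $\abs{\psi''}\leq N^2$,
\[
\int\psi(z_0)\Bigl(\int f(z)\varphi_\ell'(z-z_0)\,dz\Bigr)dz_0=\int f\,(\psi*\varphi_\ell)'\,dz\geq\frac1N-CN^3\ell\geq\frac1{2N}.
\]
Hence there is $z_0\in\operatorname{supp}\psi$ for which the inner integral is at least $1/(6N)$. Fix a real nonzero $\Phi\in C_c^\infty(\R^{d-1})$, and define
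\[
\phi_i(x)\coloneqq\varphi\Bigl(\frac{z-z_0}\ell\Bigr)(\Delta'\Phi)\Bigl(\frac{x'-y_i}\ell\Bigr).
\]
We can choose at least $c/\ell$ points $y_i$ so that these functions have disjoint supports in $B_{\rho_1}$. By \eqref{eq:Mform} and scaling,
\[
\langle\cM\phi_i,\phi_i\rangle\geq cN^{-1}\ell^{d-2},\qquad\norm{\phi_i}_\cH^2=C\ell^{d-4}.
\]
The quotient is at least $cN^{-11}\geq2\gamma$. Consequently, every $\phi$ in the span of the $\phi_i$ with $\norm\phi_\cH=1$ satisfies
\begin{equation}\label{eq:trial}
(\cA\phi,\phi)_\cH\geq\gamma,\qquad\phi=\Delta'\tilde\phi\ \text{ for some }\tilde\phi\in C_c^\infty(B_{\rho_1})\text{ with }\norm{\tilde\phi}_{H^{r+4}}\preceq1 .
\end{equation}

\textbf{Step 6: proof of (ii).} Evaluate \eqref{eq:decomposition} at $t=0$, where $\zeta^1$ vanishes. By \eqref{eq:Rwidth} for $g_0$ and by \eqref{eq:outside}, there is an admissible $V\subset H^2(B_{\rho_1})$ such that
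\[
\dist_{H^2(B_{\rho_1})}(\cR g_1(0),V)\preceq\delta\qquad\text{on }\Gamma .
\]
The span of the $\phi_i$ has dimension at least $c\Ray^{5\nu}$, which exceeds $\dim V$. So it contains a deterministic $\phi$ with $\norm\phi_\cH=1$ and $\int\Delta\phi\,\Delta v=0$ for all $v\in V$. By \eqref{eq:R}, the random variable
\[
\mathcal X\coloneqq-(\phi,\cR g_1(0))_\cH=\int_0^\tau e^{-\gamma t}\bigl(\cK(\tau-t)\phi,\Delta^{-2}\Delta'Z(t)\bigr)_\cH\,dt
\]
then satisfies
\begin{equation}\label{eq:Xsmall}
\abs{\mathcal X}\preceq\delta\qquad\text{on }\Gamma .
\end{equation}

This variable is defined on the whole probability space. It is a deterministic continuous linear functional of $W$, and so it is a centered Gaussian. For any path $\mathsf h$ in the Cameron--Martin space of $W$, the Cauchy--Schwarz inequality gives
\[
\operatorname{Var}\mathcal X\geq\frac{\mathcal X(\mathsf h)^2}{\norm{\mathsf h}^2},\qquad\norm{\mathsf h}^2=\int_0^{t_1}\norm{(-\Delta)^{r/2}\partial_t\mathsf h}_{L^2(D)}^2\,dt,
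\]
where the norm is computed in the original variables. Choose $\mathsf h$ so that the corresponding rescaled path is $Z(t)=t\Delta^2\tilde\phi$. By scaling and \eqref{eq:trial},
\[
\norm{\mathsf h}^2=\sigma^{-2}t_1(\Ray H)^2H^{d-2r}\norm{\nabla^r\Delta^2\tilde\phi}_{L^2}^2\preceq\varsigma^{-2}.
\]
For this path, $\Delta^{-2}\Delta'Z(t)=t\phi$.

Let $\Lambda\coloneqq1+\norm\cA\preceq1$. By \eqref{eq:trial}, the spectral measure of $\phi$ for $\cA$ gives mass at least $\gamma/\Lambda$ to $[0,\Lambda]$. The operator $\cK(\tau-t)$ is nonnegative, and it is at least $\frac12e^{-t\Lambda}$ on the spectral subspace of $[0,\Lambda]$. Therefore
\[
\mathcal X(\mathsf h)=\int_0^\tau te^{-\gamma t}(\cK(\tau-t)\phi,\phi)_\cH\,dt\geq\frac\gamma{2\Lambda}\int_0^1te^{-t(\Lambda+\gamma)}\,dt\geq c\gamma\Lambda^{-3}.
\]
It follows that $\varsigma\preceq(\operatorname{Var}\mathcal X)^{1/2}$, so the density of $\mathcal X$ is $\preceq1/\varsigma$. With \eqref{eq:Xsmall}, this gives $\PP(\Gamma)\preceq\delta/\varsigma$.\qed

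\appendix
\section{Well-posedness and moment bounds}\label{sec:appendix}

We prove Proposition~\ref{prop:moments}, using the original variables.

\textbf{The noise.} The $e_n$ are uniformly bounded, and $\sum_n\lambda_n^{-s}<\infty$ for $s>d/2$. Hence $(-\Delta)^{\varrho'/2}W(1)$ has all moments in every $L^q(D)$, $q<\infty$, when $\varrho'<r-d/2$. Sobolev's embedding, Doob's inequality and Brownian scaling give \eqref{eq:Wmoment}.

\textbf{Well-posedness.} Since $d\leq3$, we have $\norm u_{L^\infty}\leq C\norm u_{H^2}\leq C\Ray\norm T_{L^2}$. The variational argument of \cite[Appendix~A]{FP26} needs only this estimate, the skew-symmetry of advection and a noise of finite trace. It gives existence, uniqueness, the Markov property and continuous dependence on the initial data (see also \cite[Section~2]{FGRW16}). It also gives, for $\theta\coloneqq T-(1-z)$,
\begin{equation}\label{eq:energy}
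d\norm\theta_{L^2}^2=\Bigl(-2\norm{\nabla\theta}_{L^2}^2+2\int_Du_zT+\sigma^2\sum_n\lambda_n^{-r}\Bigr)dt+d(\text{martingale}).
\end{equation}
Pathwise, $\vartheta\coloneqq\theta-\sigma W$ vanishes on the plates and solves
\begin{equation}\label{eq:pathwise}
\partial_t\vartheta-\Delta\vartheta=-\divg(uT)+\sigma\Delta W .
\end{equation}
As $u$ is bounded, parabolic regularity shows that $T(t)$ is bounded for $t>0$. Invariant measures are therefore carried by bounded functions.

\textbf{An approximate maximum principle.} Let $v$ be either $(T-1)_+$ or $(-T)_+$. Both vanish on the plates. For $j\geq2$ and $v(0)\in L^j$, we apply It\^o's formula \cite{Kry13} to smooth truncations of $\int v^j$. The advection term vanishes, and $\sum_n\lambda_n^{-r}e_n^2\leq C$. In the limit,
\begin{equation}\label{eq:Lj}
d\int v^j\leq\Bigl(-c_j\int\abs{\nabla v^{j/2}}^2+C_j\int v^{j-2}\Bigr)dt+d(\text{local martingale}).
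\end{equation}
Poincar\'e's and Young's inequalities give $\E\int v(t)^j\leq e^{-c_jt}\int v(0)^j+C_j$. Integrate this against an invariant measure $\mu$, after truncating at a fixed level. Letting $t\to\infty$ and then removing the truncation, we get
\begin{equation}\label{eq:Ljmu}
\langle\abs T^j\rangle\leq C_j,
\end{equation}
uniformly in $\Ray$. With $j=2$, stationarity in \eqref{eq:Lj} gives $\langle\abs{\nabla v}^2\rangle\leq C$. Hence $\overline v(z)\leq Cz^{1/2}$, which implies \eqref{eq:overshoot}.

\textbf{The balances.} The first identity in \eqref{eq:balances} is the Stokes energy identity. The second statement follows from \eqref{eq:energy} and stationarity. Testing the temperature equation with functions of $z$ shows that $\overline{u_zT}-\partial_z\overline T$ is constant. Its integral over $(0,1)$ is $\Nuss$.

\textbf{Regularity.} Consider a stationary solution on the time interval $(0,2)$, and let $q$ be large. We use the parabolic $L^q$ estimates for \eqref{eq:pathwise}, localized in time. By \eqref{eq:Ljmu}, the $L^j(\PP)$ norms of $\norm{uT}_{L^q((0,2)\times D)}$ are at most $C_{j,q}\Ray$. The estimate for a right side in divergence form gives the same bound for $\norm{\nabla T}_{L^q((1/2,2)\times D)}$.

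Now write $\divg(uT)=u\cdot\nabla T$. The $W^{2,1}_q$ estimate shows that the $L^j(\PP)$ norms of $\norm\vartheta_{W^{2,1}_q((1,2)\times D)}$ are at most $C_{j,q}\Ray^2$. For large $q$, this space embeds into $L^\infty(1,2;C^{3/2})$ and into $C^{1/2}((1,2)\times D)$. The first embedding and stationarity give the second bound in \eqref{eq:sup}. For the first bound, use
\[
\norm\vartheta_{L^\infty}\leq C_n\norm\vartheta_{L^n}^{1-\alpha_n}\norm\vartheta_{C^{1/2}}^{\alpha_n}\quad\text{on }(1,2)\times D,\qquad\alpha_n\to0\text{ as }n\to\infty,
\]
together with \eqref{eq:Ljmu} and \eqref{eq:Wmoment}.

\textbf{Time averages.} Let $T(0)\in L^2(D)$ be deterministic. For $j=2$, the martingale in \eqref{eq:Lj} has quadratic variation at most $C\norm v_{L^2}^2\,dt$. It follows that $\sup_t\E\norm{T(t)}_{L^2}^4<\infty$. Then \eqref{eq:energy} bounds $\frac1t\E\int_0^t\norm{\nabla T}_{L^2}^2$ for $t\geq1$. The time-averaged laws of $T$ are therefore tight in $L^2(D)$, and their limit points are invariant by the Krylov--Bogoliubov argument. Finally, $\mathcal N=1+\abs D^{-1}\int_Du_zT$ is continuous on $L^2(D)$ and grows quadratically, so it is uniformly integrable with respect to these laws. Every limit point of the averaged heat transport thus equals $\Nuss_\mu$ for an invariant $\mu$.\qed

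\end{document}
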